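\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\jt}{\langle t\rangle}
\allowdisplaybreaks

\title{A sharp criterion for the global stability of plane waves for $(3+1)$-dimensional systems of quasilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Quasilinear wave systems with a null structure have plane traveling waves of arbitrary size. In one space dimension, such waves are globally stable as soon as they are localized and the system is hyperbolic along them. We determine exactly which waves of finite width are globally stable in three space dimensions, for general symmetric systems. The criterion is algebraic: the linearized operator must contain no term of first order in the transverse variables, other than those that also carry a derivative along the rays of the wave. When it holds, small localized perturbations exist globally, stay bounded in high Sobolev norms, decay, and scatter. When it fails, either some Sobolev norm of a linear perturbation is unbounded, or energy stays in the wave forever. In particular, such waves are stable at every amplitude for timelike minimal graphs of any codimension and for the Skyrme and Faddeev models.
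\end{abstract}

\section{Introduction}

We write points of $\R^{1+3}$ as $(x^0,x^1,x^2,x^3)=(t,x,y)$, where $y=(y_1,y_2)$, and we put
\begin{equation}
\xi=\frac{t+x}{2},\qquad \eta=\frac{t-x}{2},\qquad \p_\xi=\p_t+\p_x,\qquad \p_\eta=\p_t-\p_x .
\end{equation}
With $\mm=\operatorname{diag}(1,-1,-1,-1)$, the wave operator is $\Box=\mm^{\alpha\beta}\p_\alpha\p_\beta=\p_\xi\p_\eta-\Delta_y$. We study systems
\begin{equation}\label{sys}
A^{\alpha\beta}(v,\p v)\,\p_\alpha\p_\beta v=F(v,\p v),\qquad v:\R^{1+3}\to\R^n,
\end{equation}
with smooth coefficients, in which the $A^{\alpha\beta}=A^{\beta\alpha}$ are symmetric $n\times n$ matrices. For $z,\rho\in\R^n$ and all null covectors $\omega$, we require
\begin{align}
\label{A1} A^{\alpha\beta}(z,0)&=\mm^{\alpha\beta}g(z),\quad g(z)>0, & F(z,p)&=O(|p|^2),\\
\label{A2} A^{\alpha\beta}(z,\rho\otimes\omega)\,\omega_\alpha\omega_\beta&=O(|\rho|^2), & F(z,\rho\otimes\omega)&=O(|\rho|^3),\\
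\label{A3} A^{\alpha\beta}(z,\rho\otimes d\xi)\,\p_\alpha\xi\,\p_\beta\xi&=0, & F(z,\rho\otimes d\xi)&=0 .
\end{align}
Here \eqref{A2} is the classical null condition. Condition \eqref{A3} says that $v=f(\xi)$ solves \eqref{sys} for every profile $f$.

Fix a smooth profile $f$, of any size, such that $f'$ has compact support. The coefficients of \eqref{sys} need only be defined near the values of $(f,\p f)$. Throughout, $R\ge1$ is any number with
\[
\operatorname{supp}f'\subset I_0=(-R/4,R/4).
\]
The linearization of \eqref{sys} at $f$ annihilates all functions of $\xi$, by \eqref{A3}. It therefore has the form
\begin{equation}\label{lin}
\mathcal L=G\p_\xi\p_\eta+H\p_\eta^2+2E^j\p_\eta\p_{y_j}-\Gamma^{jl}\p_{y_j}\p_{y_l}+B\p_\eta+(P^j\p_\xi+Q^j)\p_{y_j},
\end{equation}
where the coefficients are matrices depending only on $\xi$. Let $a^{\alpha\beta}=A^{\alpha\beta}(f,\p f)$ and $a(\omega)=a^{\alpha\beta}\omega_\alpha\omega_\beta$. We assume that the system is hyperbolic along the wave, in the sense that for some constant $\Lambda>0$,
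\begin{equation}\label{hyp}
a(dt)>0,\qquad a(\omega)<0\ \text{ for all $\omega\ne0$ annihilating } X=\p_\xi+\Lambda\p_\eta .
\end{equation}
Testing with $dt=d\xi+d\eta$, with $d\eta-\Lambda\,d\xi$, and with $\zeta\cdot dy$ gives
\begin{equation}\label{hyp2}
G+H>0,\qquad G>0,\qquad \Gamma^{jl}\zeta_j\zeta_l>0\quad(0\neq\zeta\in\R^2).
\end{equation}
Conversely, if $P^1=P^2=0$, then \eqref{hyp2} implies \eqref{hyp} for all large $\Lambda$. The first two inequalities in \eqref{hyp2} are the hyperbolicity conditions used by Cha and Shao \cite{CS} in one space dimension.

We write $v=f(\xi)+u$, and we prescribe smooth data $(u,\p_tu)|_{t=0}=(u_0,u_1)$ with
\begin{equation}\label{data}
\operatorname{supp}(u_0,u_1)\subset\{|(x,y)|\le R\},\qquad \|u_0\|_{H^{N+1}}+\|u_1\|_{H^N}\le\ep .
\end{equation}
Let $\jt=(1+t^2)^{1/2}$. We call the wave \emph{globally stable} if, for every $R$ as above and every sufficiently large $N$, there are $\ep_0,C>0$ such that all data \eqref{data} with $\ep\le\ep_0$ produce a smooth solution for all $t\ge0$, and
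\begin{equation}\label{stab}
\|\p u(t)\|_{H^N(\R^3)}\le C\ep,\qquad \|\p u(t)\|_{L^2(\{|\xi|\le R\})}\le C\ep\jt^{-1/2}.
\end{equation}
Thus the perturbation stays small, and it leaves the wave as fast as a solution of $\Box u=0$ would. We prove that \emph{the wave is globally stable if and only if}
\begin{equation}\label{T}
P^1\equiv P^2\equiv Q^1\equiv Q^2\equiv0 .
\end{equation}
We call \eqref{T} the \emph{transverse null condition}.

\subsection{Stable Waves}

\begin{thm}\label{thm1}
Assume \eqref{A1}--\eqref{A3}, \eqref{hyp}, and \eqref{T}. Then $f(\xi)$ is globally stable. Moreover, given $0<\delta<1$, if $N\ge N_0(\delta)$ and $\ep_0$ is small enough, then
\begin{equation}\label{pw}
\|\p u(t)\|_{L^\infty(\R^3)}\le C\ep\jt^{-1+\delta},
\end{equation}
and there is a finite energy solution of $\Box u_+=0$ with $\|\p(u-u_+)(t)\|_{L^2(\R^3)}\to0$ as $t\to\infty$.
\end{thm}

Apart from \eqref{hyp2}, nothing is asked of $G,H,E^j,\Gamma^{jl}$, or $B$. Inside the wave, the characteristic cone may have many sheets, and their multiplicities may vary.

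\subsection{Unstable Waves}

\begin{thm}\label{thm2}
Assume \eqref{A1}--\eqref{A3} and \eqref{hyp}, and suppose that \eqref{T} fails. Then $f(\xi)$ is not globally stable. More precisely, there is a solution of $\mathcal L\dot u=0$, with smooth data supported in $\{|(x,y)|\le R\}$, with the following property.
\begin{itemize}
\item[(i)] If $(P^1,P^2)\not\equiv0$, then $\sup_{t\ge0}\|\p\dot u(t)\|_{H^m(\{|\xi|\le R\})}=\infty$ for some $m$.
\item[(ii)] If $(P^1,P^2)\equiv0$, then $\liminf_{t\to\infty}\|\p\dot u(t)\|_{L^2(\{|\xi|\le R\})}>0$. In this case set $m=0$.
\end{itemize}
Furthermore, for every $N$ and every $\ep>0$, there are $C_c^\infty$ data, whose support may be large, such that $\|u_0\|_{H^{N+1}}+\|u_1\|_{H^N}\le\ep$ and the solution $f+u$ of \eqref{sys} satisfies $\|\p u(t)\|_{H^m}\ge\ep^{-1}$ at some time in its lifespan.
\end{thm}

\begin{rem}
The hypotheses are invariant under $(t,x,y)\mapsto-(t,x,y)$, so the same results hold for negative times. We have not tried to economize on derivatives; the proof uses $N_0=30000/\delta$. Profiles with infinite tails are not treated here.
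\end{rem}

\subsection{Previous Results}

In three space dimensions, constant solutions are stable under the null condition, by the theorems of Christodoulou \cite{Ch} and Klainerman \cite{Kl}. Alinhac \cite{Al2} and Yang \cite{Ya} extended this to large solutions that decay. A plane wave has infinite energy and does not decay, so these results do not apply to it.

In one space dimension, small data were treated by Luli, Yang and Yu \cite{LYY} for semilinear systems, and by Zha \cite{Zha} for quasilinear ones. Cha and Shao \cite{CS} then proved that, for general symmetric systems with null structure, every sufficiently localized traveling wave along which the system is hyperbolic is globally stable. See also \cite{AW2} for scalar equations. The paper \cite{CS} is our starting point.

Abbrescia and Wong \cite{AW1} asked whether global simple plane waves of quasilinear wave equations survive perturbations that break the plane symmetry. They proved that this is so for the scalar membrane equation in three or more space dimensions. Their proof needs much less regularity than ours. It uses a geometric gauge in which the linearized operator is exactly $\Box$, and it allows the higher vector field energies to grow polynomially. Liu and Zhou \cite{LZ} treated the same equation in two space dimensions.

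The closest earlier work is that of Anderson and Zbarsky \cite{AZ}, on semilinear systems in $\R^{1+3}$. They discovered that the null condition alone does not make plane waves stable. They proved nonlinear stability under a further structural condition, which is the semilinear antecedent of \eqref{T}. When it fails, they proved linear instability under an additional genericity assumption.

Theorems \ref{thm1} and \ref{thm2} cover general symmetric quasilinear systems and need no genericity assumption. The mechanism in Theorem \ref{thm2}(i) has no semilinear counterpart, and it occurs even for scalar equations.

\subsection{Relation to Null Conditions}

Near the wave, the natural scaling is $(\xi,\eta,y)\mapsto(\xi,\lambda^2\eta,\lambda y)$. It gives $\p_\xi,\p_y,\p_\eta$ the weights $0,1,2$, so that $\Box$ has weight $2$. Condition \eqref{A3} removes the terms of weight $0$ from $\mathcal L$, and \eqref{T} removes those of weight $1$. In one space dimension there are no terms of weight $1$, which explains why no analogue of \eqref{T} appears in \cite{CS}.

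The form $\mm^{\alpha\beta}\p_\alpha V\p_\beta W$ is compatible with \eqref{T}, while the antisymmetric null forms in general are not. For example, the scalar equation
\[
\Box v=v_x\,v_{ty_1}-v_{y_1}v_{tx}
\]
satisfies \eqref{A1}--\eqref{A3}, and it satisfies \eqref{hyp} with $\Lambda=1$ for every $f$. On functions of $(t,x)$ it is the linear wave equation. But $P^1=-f'/4$, so no nonconstant wave is globally stable, however small it is. Remark \ref{blow} gives a system for which the failure of \eqref{T} leads to blowup.

On the other hand, Lorentz invariant theories of scalar fields satisfy \eqref{T}. Put $S^{IJ}=\mm^{\alpha\beta}\p_\alpha v^I\p_\beta v^J$, and let $\mathscr L(v,S)$ be a smooth Lagrangian. We denote its derivatives in $S$ by $\mathscr L_{IJ}$ and $\mathscr L_{IJ,KL}$.

\begin{cor}\label{cor}
Suppose that $\mathscr L(z,0)=0$ and that $g_{IJ}(z)=2\mathscr L_{IJ}(z,0)$ is positive definite. Then $f(\xi)$ is a globally stable solution of the Euler--Lagrange equations whenever the matrix
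\[
g_{IK}(f)+\mathscr L_{IJ,KL}(f,0)\,(f^J)'(f^L)'
\]
is everywhere positive definite. This holds for every $f$ in the case of timelike minimal graphs of any codimension, the Skyrme model, and the Faddeev model.
\end{cor}

\begin{proof}
The equations are $\p_\alpha(2\mathscr L_{IJ}\mm^{\alpha\beta}\p_\beta v^J)=\p\mathscr L/\p v^I$. They are symmetric because they are variational. They satisfy \eqref{A1}--\eqref{A3} because $S=0$ on every null plane wave. Since $\mm^{\alpha\beta}\p_\alpha f\,\p_\beta=\frac12f'\p_\eta$, the linearized operator is $g(f)\Box+H\p_\eta^2+B\p_\eta$, with $H_{IK}=\mathscr L_{IJ,KL}(f^J)'(f^L)'$. Hence \eqref{T} holds, and \eqref{hyp2} reduces to $g+H>0$.

Let $e_2$ denote the second elementary symmetric function of the eigenvalues. For minimal graphs,
\[
\mathscr L=1-\sqrt{\det(I-S)}=\tfrac12\operatorname{tr}S+\tfrac18(\operatorname{tr}S)^2-\tfrac12e_2(S)+O(|S|^3).
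\]
For the Skyrme and Faddeev models, $\mathscr L=\frac12\operatorname{tr}(gS)-c\,e_2(gS)$ with $c>0$. Here $g$ is the round metric of $\mathbb S^3$ or $\mathbb S^2$, in a stereographic chart containing the curve $f$. For $b\in\R^n$, the number $b\cdot Hb$ is twice the quadratic part of $\mathscr L$, evaluated at $S=\frac12(b\otimes f'+f'\otimes b)$. This matrix has at most one positive and one negative eigenvalue, so $e_2(gS)\le0$. Thus $H\ge0$ in all three cases.
\end{proof}

\subsection{Main Features}

The operator $\mathcal L$ need not have a single light cone, and the Lorentz vector fields do not commute with it even approximately. The proof of Theorem \ref{thm1} gets around this in two steps.

First, under \eqref{T}, the evolution in a slab containing the wave behaves like the heat flow in $y\in\R^2$. Energy leaves through the back of the slab, and the flux controls all derivatives tangent to the slab. Each of these derivatives then gains a factor $t^{-1/2}$, at the price of some regularity. Large coefficients are absorbed by integrating across the wave in $\xi$, an idea that we take from \cite{CS}. The term $B\p_\eta$ is removed by a change of unknown, as in \cite{AZ}. The resulting estimates resemble those for planar fronts of parabolic equations \cite{Ka} and for dissipative systems with loss of regularity \cite{HK}.

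Second, this decay is strong enough to commute the equation with \emph{one} Lorentz vector field, with an arbitrarily small growth rate. Together with a Strichartz estimate and Alinhac's ghost weight \cite{Al1}, one vector field suffices to control the null forms behind the wave. (For small data results with few vector fields, see \cite{HY}.) All losses of derivatives are recovered by interpolation with a top-order energy, which involves only translations and stays bounded.

For Theorem \ref{thm2} we avoid geometric optics, which would require assumptions on eigenvalues. In case (ii) we compute a transverse moment of the solution exactly. In case (i) the wave acts as a shear flow, and we show by counting dimensions that its first critical layer is incompatible with bounds in all Sobolev norms.

\subsection{Outline}

Section \ref{sec2} fixes the notation, recalls the standard tools, and puts the system in a convenient form. Theorem \ref{thm1} is proved in Section \ref{sec3}, and Theorem \ref{thm2} in Section \ref{sec4}.

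\section{Preliminaries}\label{sec2}

Implicit constants may depend on the system and on $f,R,N,\delta$. Unless stated otherwise, they do not depend on time or on $\ep$.

\subsection{Notations}

Let $r=|(x,y)|$. The derivatives tangent to the level sets of $\xi$ and of $t-r$ are, respectively,
\[
\bp=(\p_\eta,\p_{y_1},\p_{y_2}),\qquad Y_i=\p_i+\frac{x^i}{r}\p_t\quad(i=1,2,3).
\]
We write $\bp^jW$ for the collection of all $j$-fold derivatives of the first kind. Let $\cZ$ be the family consisting of the identity, the translations $\p_\alpha$, the six Lorentz generators, and $x^\alpha\p_\alpha$. Then $\cZ W$ denotes the collection of all $ZW$ with $Z\in\cZ$. Recall that $\Box Z=(Z+c_Z)\Box$, with $c_Z$ constant.

With $a$ ranging over spacetime multi-indices, we set
\[
|W|_m=\sum_{|a|\le m}|\p^aW|,\qquad |YW|_m=\sum_{|a|\le m}\sum_{i}|Y_i\p^aW| .
\]
The \emph{slab} is the region $-R\le\xi\le R+2$. Its section at time $t$ is $\Sigma_t\subset\R^3$, and
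\[
\|W(t)\|_{m,p}=\big\||W|_m(t)\big\|_{L^p(\Sigma_t)} .
\]
Unmarked Lebesgue norms and spatial integrals are over $\R^3$. If $W=0$ for $\xi\le-R$, then Poincar\'e's inequality in $x$ gives
\begin{equation}\label{poin}
\|W\|_{m+1,2}\lesssim\|\p W\|_{m,2}.
\end{equation}

\subsection{Some Estimates}

For symmetric matrices $h^{\alpha\beta}=h^{\beta\alpha}$ and a constant vector field $X$, define
\begin{align*}
J_h^\alpha[W]&=2XW\cdot h^{\alpha\beta}\p_\beta W-X^\alpha\,\p_\mu W\cdot h^{\mu\nu}\p_\nu W,\\
K_h[W]&=2XW\cdot(\p_\alpha h^{\alpha\beta})\p_\beta W-\p_\mu W\cdot(Xh^{\mu\nu})\p_\nu W .
\end{align*}
For any weight $\phi$, we have the identity
\begin{equation}\label{id}
\p_\alpha(\phi J_h^\alpha)=(\p_\alpha\phi)J_h^\alpha+\phi K_h+2\phi\,XW\cdot h^{\alpha\beta}\p_\alpha\p_\beta W .
\end{equation}
Let $(\omega,\nu,\mathcal T)$ be either $(d\xi,\p_\xi,\bp)$ or $(d(t-r),\p_t,Y)$. In both cases, $\p_\alpha-\omega_\alpha\nu$ is a combination of the derivatives $\mathcal T$. Substituting this into the definitions, we obtain
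\begin{align}
\label{Jb} |\omega_\alpha J_h^\alpha|&\lesssim|h^{\alpha\beta}\omega_\alpha\omega_\beta||\p W|^2+|h||\mathcal TW||\p W|,\\
\label{Kb} |K_h|&\lesssim\big(|(\p h^{\alpha\beta})\omega_\alpha\omega_\beta|+|\mathcal Th|\big)|\p W|^2+|\p h||\mathcal TW||\p W| .
\end{align}

A \emph{null form} is an expression $q(V,W)=q^{\alpha\beta}\p_\alpha V\p_\beta W$ or $q(V,W)=q^{\mu\alpha\beta}\p_\mu V\p_\alpha\p_\beta W$, with constant coefficients, such that $q^{\alpha\beta}\omega_\alpha\omega_\beta$ or $q^{\mu\alpha\beta}\omega_\mu\omega_\alpha\omega_\beta$ vanishes for null $\omega$. The same substitution gives
\begin{equation}\label{null}
|q(V,W)|\lesssim|YV||\p W|_i+|\p V||YW|_i ,
\end{equation}
with $i=0$ for the first kind and $i=1$ for the second. For each vector field $Z\in\cZ$, the expression $Zq(V,W)-q(ZV,W)-q(V,ZW)$ is again a null form; see \cite[Section 6.6]{Ho}.

\begin{Lemma}\label{flat}
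Let $0<\gamma<1$ and $\sigma=\langle t-r\rangle^{-1-\gamma}$. For smooth $W$ with compact spatial support,
\begin{gather}
\|\p W(t)\|_{L^2}+\|\sigma^{1/2}YW\|_{L^2([0,t];L^2)}+\|W\|_{L^4([0,t];L^{12})}\notag\\
\label{f1} \lesssim\|\p W(0)\|_{L^2}+\|\Box W\|_{L^1([0,t];L^2)},\\
\label{f2} \langle t-r\rangle|\p W|+\langle t+r\rangle|YW|\lesssim|\cZ W|,\\
\label{f3} \|W(t)\|_{L^\infty}\lesssim\jt^{-1+\gamma}\sum_{|b|\le2}\|\cZ\p^bW(t)\|_{L^2}.
\end{gather}
\end{Lemma}

\begin{proof}
The bound \eqref{f1} combines the ghost weight estimate \cite{Al1} with the Strichartz estimate at the energy level \cite{GV}. The bound \eqref{f2} is the usual algebraic property of the fields $Z$; see \cite[Chapter VI]{Ho}.

For \eqref{f3}, by Sobolev's inequality we may assume $t\ge8$, and it suffices to prove $\|V\|_{L^2(\mathcal B)}\lesssim t^{-1+\gamma}\|\cZ V\|_{L^2}$ for all unit balls $\mathcal B$. If the center of $\mathcal B$ lies in $r\le t/2$, then \eqref{f2} gives
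\[
\|V\|_{L^2(\mathcal B)}\lesssim\|V\|_{L^6(r\le3t/4)}\lesssim\|\nabla V\|_{L^2(r\le3t/4)}+t^{-1}\|V\|_{L^2}\lesssim t^{-1}\|\cZ V\|_{L^2}.
\]
Otherwise, $\mathcal B$ subtends a solid angle $O(t^{-2})$. We then apply H\"older's inequality and the embedding $H^1(\mathbb S^2)\subset L^{2/\gamma}(\mathbb S^2)$ on each sphere, and integrate in $r$.
\end{proof}

We also use the Landau--Kolmogorov inequality in the following form. In the coordinates $(t,\xi,y)$, let $I$ be a time interval of length at least $1$, and let $D$ be $[-R,R+2]\times\R^2$ or $[R,\infty)\times\R^2$. Let $[W]_m$ be the norm of $|W|_m$ in $L^q(I;L^p(D))$, where $1\le p,q\le\infty$. Then, uniformly in $I$,
\begin{equation}\label{interp}
[W]_m\lesssim[W]_{m_0}^{1-\theta}\,[W]_{m_1}^{\theta},\qquad\theta=\frac{m-m_0}{m_1-m_0}\in[0,1].
\end{equation}
Indeed, one extends $W$ by higher-order reflection and mollifies at scale $\lambda^{-1}\le1$ with a kernel having enough vanishing moments. This gives $[W]_m\lesssim\lambda^{m-m_0}[W]_{m_0}+\lambda^{m-m_1}[W]_{m_1}$, and one optimizes in $\lambda$.

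\subsection{Local Theory}

This subsection does not use \eqref{T}. The theorem of Hughes, Kato and Marsden \cite[Theorem III]{HKM} gives local well-posedness in $H^{N+1}\times H^N$, $N\ge3$, for symmetric second-order quasilinear systems whose coefficient of $\p_t^2$ is positive definite and whose spatial part is strongly elliptic. By \eqref{hyp}, it applies to the system for $u$ after the change $x\mapsto x-ct$ that makes $X$ parallel to $\p_t$.

Thus $C_c^\infty$ data give a unique smooth solution. It can be continued as long as $|u|_1$ stays small and $(u,\p_tu)$ stays bounded in $H^{N+1}\times H^N$. On any fixed time interval, data of sufficiently small norm $\ep$ give a solution of norm $O(\ep)$. By the energy estimate, this solution differs from the solution of $\mathcal L\dot u=0$ with the same data by $O(\ep^2)$ in $H^N\times H^{N-1}$.

\begin{Lemma}\label{speed}
Let $u\in C^\infty([t_0,t_1];H^\infty)$. Suppose that in $r\ge r_0$ its Cauchy data at $t_0$ vanish and $|a^{\alpha\beta}\p_\alpha\p_\beta u|\le C_u|u|_1$. Then $u=0$ for $r\ge r_0+c_*(t-t_0)$. The speed $c_*$ depends only on $C^1$ bounds for $a^{\alpha\beta}$ and on the constants in \eqref{hyp}, and not on $C_u$.
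\end{Lemma}

\begin{proof}
The density $J_a^0$ is a positive multiple of $Xu\cdot a(dt)Xu$, plus a strongly elliptic form in $\nabla u$. Let $\vartheta$ be a smooth bounded function on $\R^3$ with $|\nabla\vartheta|\le1$ and $\vartheta<0$ on $r\le r_0$. Put $\phi=e^{2\lambda(\vartheta-c_*(t-t_0))}$, with $\lambda\ge1$. By G\aa rding's inequality, for a large fixed $C_1$,
\[
\mathcal E=\int\phi\,(J_a^0+C_1\lambda^2|u|^2)\simeq\int\phi\,(|\p u|^2+\lambda^2|u|^2).
\]
By \eqref{id}, $\mathcal E'\le(C\lambda+CC_u-2c_*\lambda)\mathcal E+o(1)$ as $\lambda\to\infty$, and $\mathcal E(t_0)=o(1)$. Taking $c_*=C$ and letting $\lambda\to\infty$, we find $u=0$ where $\vartheta>c_*(t-t_0)$.
\end{proof}

In $\xi<-R$ the background is constant and $|\Box u|\le C_u|u|_1$, so the usual uniqueness theorem in backward light cones applies there. Hence, for data supported in $r\le R$, both the nonlinear and the linearized solutions are supported in
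\begin{equation}\label{supp}
\{\xi\ge-R\}\cap\{r\le R+c_*t\}.
\end{equation}

\subsection{The Reduced System}\label{red}

Assume \eqref{T}. Let $M(\xi)$ be the invertible matrix that solves $GM'+BM=0$ and equals $g(f(R))^{-1/2}$ for $\xi\ge R$. We put $u=Mw$ and multiply \eqref{sys} by $M^T$. Keeping the letters $G,H,E^j,\Gamma^{jl},a^{\alpha\beta}$ for $M^TGM$ and so on, we obtain
\begin{gather}
\label{redsys} Lw=\cN,\qquad\cN=\mathcal F-h^{\alpha\beta}\p_\alpha\p_\beta w,\\
L=a^{\alpha\beta}\p_\alpha\p_\beta=G\p_\xi\p_\eta+H\p_\eta^2+2E^j\p_\eta\p_{y_j}-\Gamma^{jl}\p_{y_j}\p_{y_l}.
\end{gather}
The inequalities \eqref{hyp2} still hold, and $L=\Box$ for $\xi\ge R$. Here $\mathcal F$ and
\[
h^{\alpha\beta}=M^T\big(A^{\alpha\beta}(v,\p v)-A^{\alpha\beta}(f,\p f)\big)M
\]
are smooth functions of $(\xi,w,\p w)$. At $(w,\p w)=0$, the matrices $h^{\alpha\beta}$ vanish, and $\mathcal F$ vanishes to second order.

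By \eqref{A3}, both $h^{\xi\xi}$ and $\mathcal F$ vanish whenever $\bp w=0$. Therefore $\cN$ is a sum of terms
\begin{equation}\label{str1}
c(\xi,w,\p w)\,\p^bw\;\p^{b'}\bp w,\qquad|b|+|b'|\le2,\quad|b'|\le1,
\end{equation}
with $c$ smooth.

For $\xi\ge R$, the map $w\mapsto v$ is affine and the system again satisfies \eqref{A1} and \eqref{A2}. We write it there as
\begin{equation}\label{ext}
\tilde g(w)\Box w+h_1^{\alpha\beta}(w,\p w)\p_\alpha\p_\beta w=\mathcal F,\qquad\tilde g(0)=I,\quad h_1^{\alpha\beta}(w,0)=0 .
\end{equation}
Thus, for $\xi\ge R$, the components of $\cN=\tilde g^{-1}(\mathcal F-h_1^{\alpha\beta}\p_\alpha\p_\beta w)$ are sums of terms
\begin{equation}\label{str2}
c(w)\,q(w^I,w^J)\qquad\text{and}\qquad c(w,\p w)\,\p w\,\p w\,\p^bw\quad(1\le|b|\le2),
\end{equation}
where $q$ is a null form.

\section{Proof of Theorem \ref{thm1}}\label{sec3}

Set
\[
\gamma=\delta/100,\qquad N\ge300/\gamma,\qquad k=\lfloor2N/3\rfloor,\qquad\ep_1=\ep^{3/4}.
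\]
We suppose that $w$ exists on $[0,T]$, where $T\ge2$, and that for $0\le t\le T$,
\begin{align}
\label{B1} \big\||\p w|_N(t)\big\|_{L^2}&\le\ep_1,\\
\label{B2} \jt^{(j+1)/2}\|\bp^jw(t)\|_{k,2}&\le\ep_1\qquad(j=0,1,2),\\
\label{B3} \jt^{-\gamma}\int_0^t\big\||\Box\cZ w|_k(s)\big\|_{L^2}\,ds&\le\ep_1 .
\end{align}
On $[0,2]$, the left-hand sides are $O(\ep)$ by the local theory, with time derivatives computed from the equation. We will show that they are $O(\ep)$ on all of $[0,T]$, uniformly in $T$.

Note that $\ep_1^2\le\ep$ and $\ep_1^3\le\ep^2$. Note also that \eqref{B1} and Sobolev's inequality give $|w|_k\lesssim\ep_1$ everywhere. When at most $N$ derivatives are applied to \eqref{str1} or \eqref{str2}, each resulting product has at most one factor of order greater than $N/2+2$, and $N/2+2\le k-2$.

\subsection{Linear Estimates in the Slab}

In this subsection, $W$ is any smooth function that vanishes for $\xi\le-R$ and decreases rapidly in $y$. We abbreviate $W_j=\p_{y_j}W$ and $\Gamma[W]=W_j\cdot\Gamma^{jl}W_l$. For $X=\p_\xi+\Lambda\p_\eta$, one computes
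\begin{align}
\label{Jxi} J_a^\xi&=W_\eta\cdot(\Lambda G-H)W_\eta-2W_\eta\cdot E^jW_j+\Gamma[W],\\
J_a^0&=W_\xi\cdot GW_\xi+2W_\xi\cdot HW_\eta+W_\eta\cdot\big(\Lambda(G+H)-H\big)W_\eta\notag\\
&\qquad+2(W_\xi-W_\eta)\cdot E^jW_j+(1+\Lambda)\Gamma[W],\\
\label{Ka} K_a&=W_\eta\cdot(\Lambda G'-H')W_\eta-2W_\eta\cdot(E^j)'W_j+\Gamma'[W].
\end{align}
The essential point is that $W_\xi$ does not appear in \eqref{Jxi} or \eqref{Ka}. By \eqref{hyp2} and Plancherel's theorem, $\int\Gamma[W]\,dy\gtrsim\int|\p_yW|^2dy$. We can therefore fix $\Lambda$ so large that, for all $(t,x)$,
\begin{equation}\label{coer}
\int J_a^0\,dy\simeq\int|\p W|^2dy,\qquad\int J_a^\xi\,dy\simeq\int|\bp W|^2dy .
\end{equation}

Let $\chi(\xi)$ be smooth and nonincreasing, with $0\le\chi\le1$ and $\chi=0$ for $\xi\ge R+2$. For $\kappa\ge1$, put $\phi=\chi e^{-\kappa\xi}$, so that $-\phi'\ge\kappa\phi$. Define
\[
\mathcal E_m(t)=\int\phi\,|\p W|_m^2,\qquad\mathcal D_m(t)=\int|\phi'|\,|\bp W|_m^2 .
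\]

\begin{Lemma}\label{energy}
For each $m$ there is a $\kappa$ such that, for $s\le t$ and uniformly in $\chi$,
\[
\mathcal E_m(t)+\int_s^t\mathcal D_m\lesssim\mathcal E_m(s)+\sum_{|b|\le m}\bigg|\int_s^t\!\!\int\phi\,X\p^bW\cdot G\p^b(G^{-1}LW)\bigg| .
\]
\end{Lemma}

\begin{proof}
Denote the last sum by $\mathcal I$. Let $|b|\le i\le m$, and write $W_b=\p^bW$. The operator $G^{-1}L$ is $\p_\xi\p_\eta$ plus terms $c(\xi)\bp^2$. Hence $LW_b-G\p^b(G^{-1}LW)$ is a sum of terms $c(\xi)\bp_\mu\bp_\nu W_{b'}$ with $|b'|<|b|$.

Given such a term, set $V=\phi\,c\,\bp_\nu W_{b'}$. Since $\bp\xi=0$, its product with $\phi XW_b$ is
\[
XW_b\cdot\bp_\mu V=\bp_\mu(XW_b\cdot V)-X(\bp_\mu W_b\cdot V)+\bp_\mu W_b\cdot XV .
\]
Here $|V|\lesssim\phi|\bp W|_{i-1}$ and $|XV|\lesssim\phi|\bp W|_i+|\phi'||\bp W|_{i-1}$.

We now integrate \eqref{id}, with $h=a$, for each $W_b$. Using \eqref{Ka}, \eqref{coer}, and $\phi\le\kappa^{-1}|\phi'|$, we obtain
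\[
\mathcal E_i(t)+\int_s^t\mathcal D_i\lesssim\mathcal E_i(s)+\mathcal I+(\mathcal E_i\mathcal E_{i-1})^{1/2}(t)+\int_s^t\Big(\kappa^{-1}\mathcal D_i+(\mathcal D_i\mathcal D_{i-1})^{1/2}\Big),
\]
where $\mathcal E_{-1}=\mathcal D_{-1}=0$. The constant is independent of $\kappa$ and $\chi$. For large $\kappa$, the claim follows from Young's inequality and induction on $i$.
\end{proof}

\begin{Lemma}\label{heat}
For $m\ge0$ and $0\le j\le3$,
\begin{align*}
\|\bp^jW(t)\|_{m,2}&\lesssim\jt^{-\frac{j+1}2}\|W(0)\|_{m+7,1}+\|LW(t)\|_{m+7,2}\\
&\quad+\int_0^t\langle t-s\rangle^{-\frac j2}\min\Big\{\|LW(s)\|_{m+7,2},\ \langle t-s\rangle^{-\frac12}\|LW(s)\|_{m+7,1}\Big\}\,ds .
\end{align*}
\end{Lemma}

\begin{proof}
Suppose first that $LW=0$. Letting $\chi$ increase to the indicator function of $\xi<R+2$ in Lemma \ref{energy}, we get
\begin{equation}\label{diss}
\|\p W(t)\|_{m,2}^2+\int_s^t\|\bp W\|_{m,2}^2\lesssim\|\p W(s)\|_{m,2}^2 .
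\end{equation}
Since $\bp$ commutes with $L$, we may apply \eqref{diss} first to $\bp W$ and then to $W$. This yields
\[
(t-s)\|\p\bp W(t)\|_{m,2}^2\lesssim\int_s^t\|\p\bp W\|_{m,2}^2\lesssim\|\p W(s)\|_{m+1,2}^2 .
\]
Let $\tau=\langle t-s\rangle$. Iterating over $j$ equal subintervals of $[s,t]$ and using \eqref{poin}, we find that for every $j\ge0$,
\begin{equation}\label{L2}
\|\bp^jW(t)\|_{m,2}\lesssim\tau^{-j/2}\|W(s)\|_{m+j+1,2}.
\end{equation}

Next, $\widetilde W=(1-\tau\Delta_y)^{-1}W$ is also a solution. The operator $(1-\tau\Delta_y)^{-1}$ maps $L^1(\R^2)$ to $L^2(\R^2)$ with norm $O(\tau^{-1/2})$. We write $W=\widetilde W-\tau\Delta_y\widetilde W$ and apply \eqref{L2} to $\widetilde W$, with $j$ and with $j+2$. Using also the embedding $W^{1,1}\subset L^2$ on a bounded interval in $x$, we obtain
\begin{equation}\label{L1}
\|\bp^jW(t)\|_{m,2}\lesssim\tau^{-j/2}\|\widetilde W(s)\|_{m+j+3,2}\lesssim\tau^{-(j+1)/2}\|W(s)\|_{m+j+4,1}.
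\end{equation}

In general, $W=W^{\rm hom}+\int_0^tW^s\,ds$. Here $W^{\rm hom}$ is the homogeneous solution with the data of $W$, and $W^s$ is the homogeneous solution with data $(0,(G+H)^{-1}LW(s))$ at time $s$. The equation gives the pointwise bounds $|W^{\rm hom}(0)|_l\lesssim|W(0)|_l$ and $|W^s(s)|_l\lesssim|LW(s)|_l$. Derivatives that fall on the upper limit of the integral produce terms bounded by $|LW(t)|_{m+3}$. The lemma now follows from \eqref{L2} and \eqref{L1}.
\end{proof}

\subsection{Low-Order Estimates}

\subsubsection{Decay in the Slab}

Agmon's inequality in $y$ and Sobolev's inequality in $x$ give $\|V\|_{0,\infty}^2\lesssim\|V\|_{1,2}\|\bp^2V\|_{1,2}$. Hence \eqref{B2} implies
\begin{equation}\label{slabpw}
\|w\|_{k-1,\infty}\lesssim\ep_1\jt^{-1},\qquad\|\bp w\|_{k-2,\infty}\lesssim\ep_1\jt^{-5/4}.
\end{equation}
By \eqref{str1}, we have $|\cN|_{k-3}\lesssim|w|_{k-1}|\bp w|_{k-2}$ and $|\cN|_{N-1}\lesssim|w|_{k-1}|w|_{N+1}$ in the slab. Therefore
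\begin{gather*}
\|\cN\|_{k-3,2}\lesssim\ep_1^2\jt^{-2},\qquad\|\cN\|_{k-3,1}\lesssim\ep_1^2\jt^{-3/2},\\
\|\cN\|_{N-1,2}+\|\cN\|_{N-1,1}\lesssim\ep_1^2 .
\end{gather*}
We apply \eqref{interp} on unit time intervals, with $q=\infty$ and $\theta=18/(N-k+2)\le\gamma/4$. This gives
\begin{equation}\label{Nb}
\|\cN\|_{k+15,2}\lesssim\ep\jt^{-2+\gamma/2},\qquad\|\cN\|_{k+15,1}\lesssim\ep\jt^{-3/2+\gamma/2}.
\end{equation}
In Lemma \ref{heat}, we use the second of these bounds for $s\le t/2$ and the first for $s\ge t/2$. We conclude that
\begin{align}
\label{imp2} \|\bp^jw\|_{k+8,2}&\lesssim\ep\jt^{-(j+1)/2}\qquad(j=0,1,2),\\
\label{three} \|\bp^3w\|_{k+8,2}&\lesssim\ep\jt^{-2+\gamma/2}.
\end{align}
In particular, \eqref{B2} is improved.

We need one weighted estimate as well. The function $L(y_jw)$ equals $y_j\cN$ plus terms $c(\xi)\bp w$. By \eqref{supp}, \eqref{Nb}, and \eqref{imp2}, we have $\|L(y_jw)\|_{k+8,2}\lesssim\ep\jt^{-1+\gamma/2}$. Lemma \ref{heat}, with the first entry of the minimum, then gives $\|\bp^2(y_jw)\|_{k+1,2}\lesssim\ep\jt^{-1+\gamma}$. Commuting $y_j$ with the derivatives produces terms controlled by \eqref{imp2} with $j=1$. Thus
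\begin{equation}\label{yw}
\big\|\langle y\rangle|\bp^2w|_{k+1}\big\|_{L^2(\Sigma_t)}\lesssim\ep\jt^{-1+\gamma}.
\end{equation}

\subsubsection{Decay in the Whole Space}

Let $\sigma=\langle t-r\rangle^{-1-\gamma}$, and set
\[
\Phi(t)=\big\||\cZ w|_{k-1}(t)\big\|_{L^\infty},\qquad\Theta(t)=\jt^{-1+3\gamma}\Phi(t).
\]
By \eqref{B3}, \eqref{f1}, and the embedding $W^{1,12}\subset L^\infty$,
\begin{equation}\label{Zb}
\big\||\p\cZ w|_k(t)\big\|_{L^2}+\big\|\sigma^{1/2}|Y\cZ w|_k\big\|_{L^2([0,t];L^2)}+\|\Phi\|_{L^4(0,t)}\lesssim\ep_1\jt^\gamma .
\end{equation}
It then follows from \eqref{f3} that
\begin{equation}\label{dec}
|\p w|_{k-2}\lesssim\ep_1\jt^{-1+2\gamma}.
\end{equation}
On the support of $w$ we have $\langle t-r\rangle\lesssim\jt$. So \eqref{f2} and \eqref{dec} give
\begin{equation}\label{Th}
|Yw|_{k-2}\lesssim\Theta,\qquad\sigma^{-1}|\p w|_{k-2}^2+|\p w|_{k-2}|\cZ w|_{k-1}\lesssim\ep_1\Theta .
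\end{equation}
Finally, H\"older's inequality and \eqref{Zb} show that, for $2\le\tau\le T$,
\begin{equation}\label{Thint}
\int_{\tau/2}^\tau\Theta\lesssim\ep_1\tau^{-\frac14+4\gamma},\qquad\int_0^T\Theta\lesssim\ep_1 .
\end{equation}

\subsubsection{Estimates for $\Box\cZ w$}

In the slab, \eqref{redsys} shows that $\Box w$ is $G^{-1}\cN$ plus terms $c(\xi)\bp^2w$. Each vector field $Z\in\cZ$ is $(Z\xi)\p_\xi$ plus a combination of the $\bp$ with affine coefficients. Moreover, $Z\xi$ is an affine function of $(\xi,y)$ alone. Hence, in the slab,
\[
|\Box\cZ w|_k\lesssim\langle y\rangle|\bp^2w|_{k+1}+\jt|\bp^3w|_k+\jt|\cN|_{k+1}.
\]
By \eqref{Nb}, \eqref{three}, and \eqref{yw},
\begin{equation}\label{Zslab}
\|\Box\cZ w\|_{k,2}\lesssim\ep\jt^{-1+\gamma}.
\end{equation}

For $\xi\ge R$, we use \eqref{str2}, the commutation property of null forms, and \eqref{null}. These give
\[
|\Box\cZ w|_{k-3}\lesssim|Yw|_{k-2}|\p\cZ w|_{k-2}+|\p w|_{k-2}|Y\cZ w|_{k-2}+|\p w|_{k-2}^2|\cZ w|_{k-1}.
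\]
Let $[\,\cdot\,]_m$ be the norms in \eqref{interp} for $L^1([\tau/2,\tau];L^2(\xi\ge R))$, where $2\le\tau\le T$. By \eqref{B1} and \eqref{Zb}--\eqref{Thint},
\[
[\Box\cZ w]_{k-3}\lesssim\ep_1\tau^\gamma\int_{\tau/2}^\tau\Theta+\ep_1\tau^\gamma\bigg(\ep_1\int_{\tau/2}^\tau\Theta\bigg)^{1/2}\lesssim\ep_1^2\tau^{-\frac18+3\gamma}\le\ep\,\tau^{-\frac1{12}}.
\]
On the other hand, $|\Box\cZ w|_{N-2}\lesssim\jt|\cN|_{N-1}$, so $[\Box\cZ w]_{N-2}\lesssim\ep\tau^2$ by \eqref{B1}. Applying \eqref{interp} with $\theta\le9/N$, we obtain
\begin{equation}\label{Zext}
[\Box\cZ w]_k\lesssim\ep\,\tau^{-1/20}.
\end{equation}
We integrate \eqref{Zslab} and sum \eqref{Zext} over dyadic intervals. This shows that the left-hand side of \eqref{B3} is $O(\ep)$.

\subsection{Top-Order Energy Estimates}

In this subsection, $W=\p^bw$ with $|b|\le N$.

\subsubsection{Estimates in the Slab}

We apply Lemma \ref{energy} to $w$, with $m=N$ and with a fixed $\chi$ that equals $1$ for $\xi\le R+1$. By \eqref{str1},
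\begin{gather*}
G\p^b(G^{-1}\cN)=-h^{\alpha\beta}\p_\alpha\p_\beta W+\mathcal R,\\
|\mathcal R|\lesssim|\bp w|_{k-2}|w|_{N+1}+|w|_{k-1}|\bp w|_N .
\end{gather*}
We also have
\[
|h|+|\p h|\lesssim|w|_2,\qquad|h^{\xi\xi}|+|\p h^{\xi\xi}|+|\bp h|\lesssim|\bp w|_1 .
\]
So \eqref{Jb} and \eqref{Kb}, with $\omega=d\xi$, together with \eqref{slabpw}, give
\begin{equation}\label{err1}
|J_h^\xi|+|K_h|+|XW||\mathcal R|\lesssim\ep_1\jt^{-5/4}|w|_{N+1}^2+\ep_1\jt^{-1}|\bp w|_N|w|_{N+1}.
\end{equation}
By \eqref{B1} and \eqref{poin}, $\|w\|_{N+1,2}\lesssim\ep_1$. Hence the spacetime integral of the right-hand side of \eqref{err1} against $\phi+|\phi'|$ is
\[
O\bigg(\ep_1^3+\ep_1^2\Big(\int_0^t\mathcal D_N\Big)^{1/2}\bigg).
\]
We integrate the term $\phi\,XW\cdot h^{\alpha\beta}\p_\alpha\p_\beta W$ by means of \eqref{id}. The boundary terms $\int\phi J_h^0$ are $O(\ep_1^3)$, and the other terms are covered by \eqref{err1}. Lemma \ref{energy} and Young's inequality now yield
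\begin{equation}\label{top1}
\mathcal E_N(t)+\int_0^t\mathcal D_N\lesssim\ep^2 .
\end{equation}
By \eqref{Jxi} and \eqref{err1}, this also bounds the flux through the back of the slab:
\begin{equation}\label{flux}
\int_0^t\!\!\int_{R\le\xi\le R+1}|J^\xi_{a+h}[W]|\lesssim\ep^2 .
\end{equation}

\subsubsection{Estimates Behind the Wave}

For $\xi\ge R$, put $\mathsf A=a+h=\mm\,\tilde g(w)+h_1$ and $\omega=d(t-r)$. We apply $\tilde g\,\p^b\tilde g^{-1}$ to \eqref{ext}. By \eqref{str2} and \eqref{null}, we get $\mathsf A^{\alpha\beta}\p_\alpha\p_\beta W=\mathcal R'$, where
\[
|\mathcal R'|\lesssim\big(|Yw|_{k-2}+|\p w|_{k-2}^2\big)|\p w|_N+|\p w|_{k-2}|Yw|_N .
\]
Since $\omega$ is null, the null condition also gives
\begin{gather*}
|h_1^{\alpha\beta}\omega_\alpha\omega_\beta|+|(\p\mathsf A^{\alpha\beta})\omega_\alpha\omega_\beta|+|Y\mathsf A|\lesssim|Yw|_1+|\p w|_1^2,\\
|h_1|+|\p\mathsf A|\lesssim|\p w|_1 .
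\end{gather*}
From \eqref{Jb}, \eqref{Kb}, and \eqref{Th}, we deduce
\begin{equation}\label{err2}
|\omega_\alpha J_{h_1}^\alpha|+|K_{\mathsf A}|+|XW||\mathcal R'|\lesssim\Theta|\p w|_N^2+(\ep_1\Theta\sigma)^{1/2}|Yw|_N|\p w|_N .
\end{equation}

The field $X$ is future timelike for $\mm$, and $\mathsf A-\mm I$ is small. Hence $J^0_{\mathsf A}\simeq|\p W|^2$. Moreover, $\omega_\alpha J^\alpha_{\mm\tilde g}\gtrsim|YW|^2$. Indeed, this quantity is linear in the multiplier, it is nonnegative for future causal multipliers, and it equals $\sum_iY_iW\cdot\tilde gY_iW$ for the multiplier $\p_t$.

Let $\tilde\chi(\xi)\ge0$ be smooth, equal to $0$ for $\xi\le R$ and to $1$ for $\xi\ge R+1$. Define
\[
\psi=\exp\bigg(-\int_{-\infty}^{t-r}\langle s\rangle^{-1-\gamma}ds\bigg)\simeq1,\qquad\Psi=\tilde\chi\psi ,
\]
so that $d\Psi=\tilde\chi'\psi\,d\xi-\sigma\Psi\omega$. We integrate \eqref{id} with the weight $\Psi$ and the coefficients $\mathsf A$, and we sum over $b$. The term containing $\tilde\chi'$ is controlled by \eqref{flux}. The other error terms are controlled by \eqref{err2}, \eqref{Thint}, and \eqref{B1}. We arrive at
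\[
\int\Psi|\p w|_N^2(t)+\int_0^t\!\!\int\sigma\Psi|Yw|_N^2\lesssim\ep^2+\ep_1^3+\ep_1^2\bigg(\int_0^t\!\!\int\sigma\Psi|Yw|_N^2\bigg)^{1/2}.
\]
The left-hand side is therefore $O(\ep^2)$. Since $\phi+\Psi\gtrsim1$ for $\xi\ge-R$, this and \eqref{top1} show that the left-hand side of \eqref{B1} is $O(\ep)$.

\subsection{Conclusion of the Proof}

We have proved \eqref{B1}--\eqref{B3} with $C\ep$ in place of $\ep_1$, and $C\ep\le\ep_1/2$ when $\ep_0$ is small. By \eqref{supp}, $\|w(t)\|_{L^2}$ is also bounded on bounded time intervals. The continuation criterion and a continuity argument show that the solution is global. All the estimates above then hold with $C\ep$ in place of $\ep_1$.

Recall that $u=Mw$ and that $M'$ is supported in the slab. The bounds \eqref{stab} follow from \eqref{B1}, \eqref{poin}, and \eqref{imp2}. The bound \eqref{pw} follows from \eqref{slabpw} and \eqref{dec}. Finally, \eqref{Nb}, \eqref{imp2}, and \eqref{Zext} show that $\Box w\in L^1([0,\infty);L^2)$. So $w$ converges in the energy norm to a free wave $w_+$. By \eqref{imp2}, the energy of $u-M(R)w$ tends to zero, and we may take $u_+=M(R)w_+$. This proves Theorem \ref{thm1}.

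\section{Proof of Theorem \ref{thm2}}\label{sec4}

\subsection{The Case $(P^1,P^2)\not\equiv0$}

We use the coordinates $(t,\xi,y)$. In them, the fields $\p_\eta$ and $\p_\xi$ of \eqref{lin} become $\p_t$ and $\p_t+\p_\xi$. Fix a nonzero $\chi\in C_c^\infty(\{|y|<R/2\})$. For $\varphi\in C_c^\infty(I_0;\R^n)$, let $u_\varphi$ solve
\[
\mathcal Lu_\varphi=0,\qquad u_\varphi(0)=0,\qquad(G+H)\p_tu_\varphi(0)=\varphi(\xi)\chi(y).
\]
These data are supported in $r\le R$. Suppose, for a contradiction, that $\p u_\varphi(t)$ is bounded in $H^m(\{|\xi|\le R\})$ for every $\varphi$ and $m$. By \eqref{supp}, the same is then true of $u_\varphi(t)$.

\subsubsection{Reduction to an Ordinary Differential Equation}

Choose a countable set $\mathscr D\subset C_c^\infty(I_0;\R^n)$ that contains a dense subset of $C_c^\infty(I;\R^n)$ for each interval $I\subset I_0$ with rational endpoints. Let a hat denote the Fourier transform in $y$. By the theorems of Plancherel and Fubini, almost every $\zeta\in\R^2$ satisfies
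\[
\int_0^\infty\jt^{-2}\|\hat u_\varphi(t,\cdot,\zeta)\|_{H^m(-R,R)}^2\,dt<\infty\qquad\text{for all }m\text{ and all }\varphi\in\mathscr D .
\]
Fix such a $\zeta$, for which in addition $\hat\chi(\zeta)\ne0$ and $P=\zeta_jP^j\not\equiv0$.

For $\varphi$ in the complex span of $\mathscr D$, set $U(\xi,s)=\hat\chi(\zeta)^{-1}\int_0^\infty e^{-st}\hat u_\varphi(t,\xi,\zeta)\,dt$. This function is holomorphic in $\operatorname{Re}s>0$, and for every $j$,
\begin{equation}\label{lap}
|\p_\xi^jU(\xi,s)|\le C_j(\operatorname{Re}s)^{-3/2}\qquad(|\xi|\le R,\ 0<\operatorname{Re}s\le1).
\end{equation}
It solves
\begin{equation}\label{ode}
D_sU:=(sG+iP)\,\p_\xi U+C(\xi,s)U=\varphi,\qquad U(-R,s)=0,
\end{equation}
where the matrix $C(\xi,s)$ is smooth in $\xi$ and polynomial in $s$.

\subsubsection{Regularity at the First Critical Layer}

The function
\[
\lambda(\xi)=\max_{\xi'\le\xi}\big\|G^{-1/2}PG^{-1/2}(\xi')\big\|
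\]
is Lipschitz, nondecreasing, and not constant. So there is a $\xi_0\in I_0$ with $\lambda'(\xi_0)>0$. Write $d=d(\xi)=\xi_0-\xi$. For some $c>0$, we then have $\lambda(\xi_0)-\lambda(\xi)\ge2cd$ on $[-R,\xi_0]$. In particular, the maximum that defines $\lambda(\xi_0)$ is attained at $\xi_0$. As $P$ is symmetric, one of the two numbers $s_0=\pm i\lambda(\xi_0)$ makes
\[
K_0=(s_0G+iP)(\xi_0)
\]
a singular matrix.

If $-R\le\xi'\le\xi<\xi_0$ and $|s-s_0|\le cd(\xi)$, then $|s|-\lambda(\xi')\ge cd(\xi')$. Hence
\begin{equation}\label{inv}
\big\|(sG+iP)^{-1}(\xi')\big\|\lesssim1/d(\xi').
\end{equation}
Thus \eqref{ode} extends $U(\xi,\cdot)$ holomorphically to the disc $|s-s_0|<cd$. On this disc, Gronwall's inequality and differentiation of \eqref{ode} give $|\p_\xi^jU|\le C_jd^{-\nu_j}$, for some exponents $\nu_j$.

We claim that $U(\cdot,s_0)$ is smooth up to $\xi_0$. For small $d$, expand $\p_\xi^jU(\xi,\cdot)$ in a Taylor series about $s_0+d^2$, and evaluate the series at $s_0$. We bound its $l$-th term in two ways. Cauchy's estimate on a circle of radius $d^2/2$, together with \eqref{lap}, gives the bound $C_j2^ld^{-3}$. Cauchy's estimate on a circle of radius $cd/2$ gives the bound $C_jd^{-\nu_j}(2d/c)^l$. Using the first for $l\le\nu_j$ and the second for $l>\nu_j$, we obtain
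\[
|\p_\xi^jU(\xi,s_0)|\le C_j'\,d^{-3}.
\]
The exponent does not depend on $j$. Integrating four times in $\xi$ shows that every derivative is bounded, which proves the claim.

\subsubsection{A Count of Dimensions}

Fix $\xi_1\in I_0$ with $\xi_1<\xi_0$, and let $\mathscr U=C^\infty([\xi_1,\xi_0];\mathbb C^n)$. For $l\ge1$, define
\[
\mathscr Y_l=\{U\in\mathscr U:U=O(d^l)\},\qquad\mathscr X_l=\{U\in\mathscr Y_l:K_0\,\p_\xi^lU(\xi_0)=0\}.
\]
These spaces have codimensions $nl$ and $nl+\operatorname{rank}K_0$, respectively. Since $D_{s_0}\mathscr X_l\subset\mathscr Y_l$, there is an induced map
\[
\overline D:\mathscr U/\mathscr X_l\to\mathscr U/\mathscr Y_l .
\]
By density, every finite jet at $\xi_0$ is attained by some $\varphi$ in the span of $\mathscr D$. The claim above then shows that $\overline D$ is onto. Consequently, $\dim\ker\overline D=\operatorname{rank}K_0<n$.

Now take an interval $I\subset I_0$ with rational endpoints that lies to the left of $\xi_1$. Solving \eqref{ode} with $s=s_0$ defines a continuous map $\varphi\mapsto U(\xi_1,s_0)$ from $C_c^\infty(I;\mathbb C^n)$ to $\mathbb C^n$. This map is onto, as one sees by cutting off homogeneous solutions inside $I$. It remains onto when restricted to a dense subspace. By the claim, all solutions of $D_{s_0}U=0$ on $[\xi_1,\xi_0)$ therefore belong to $\mathscr U$.

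These solutions form a space of dimension $n$, which projects into $\ker\overline D$. So for every $l$, some nonzero solution lies in $\mathscr X_l$ and is $O(d^l)$. However, \eqref{inv} shows that homogeneous solutions satisfy $|\p_\xi U|\le\nu|U|/d$ for a fixed $\nu$. Each nonzero one is thus bounded below by a positive multiple of $d^\nu$. Taking $l>\nu$ gives a contradiction, and (i) is proved.

\subsection{The Case $(P^1,P^2)\equiv0$}

The substitution $\dot u=Mw$ of Section \ref{red} turns the linearized system into
\[
(L+Q^j\p_{y_j})w=0,
\]
where $Q^j$ now stands for $M^TQ^jM$. We may assume $Q^1\not\equiv0$.

We first show that, for data supported in $r\le R$,
\begin{equation}\label{parab}
|y|\lesssim t^{1/2}\quad\text{on}\quad\operatorname{supp}w\cap\{|\xi|\le R,\ t\ge1\}.
\end{equation}
For $0<\kappa\le1$, set $\eta'=\kappa^2\eta$, $y'=\kappa y$, $t'=\xi+\eta'$, and $x'=\xi-\eta'$. In these coordinates, $\kappa^{-2}L$ has the same form as $L$, with $\kappa^2H$ and $\kappa E^j$ in place of $H$ and $E^j$. It satisfies \eqref{hyp2}, and hence \eqref{hyp}, uniformly in $\kappa$.

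Multiply $w$ by a function of $t$ that vanishes for $t\le\frac12$ and equals $1$ for $t\ge1$. Since $t'=\kappa^2t+(1-\kappa^2)\xi$, \eqref{supp} shows that the product vanishes for $t'\le-R$ and has compact support on each level set of $t'$. It solves the equation outside a set that is bounded in the new coordinates, uniformly in $\kappa$. By Lemma \ref{speed}, $|y'|\lesssim1+|t'|$ on its support. Choosing $\kappa=t^{-1/2}$ gives \eqref{parab}.

The map $\varphi\mapsto Q^1\varphi$ has infinite rank on $C_c^\infty(I_0;\R^n)$. So we can choose $\varphi$ with $Q^1\varphi\not\equiv0$ and $\int G^{-1}Q^1\varphi\,d\xi=0$. Then $\varphi_1(\xi)=\int_{-\infty}^\xi G^{-1}Q^1\varphi$ is a nonzero element of $C_c^\infty(I_0;\R^n)$. Choose $\chi_0,\chi_1\in C_c^\infty(\{|y|<R/2\})$ with $\int y_1^i\chi_j\,dy=\delta_{ij}$ for $i,j\in\{0,1\}$. Let $w$ be the solution that has the same Cauchy data as $\varphi(\xi)\chi_0(y)+\eta\varphi_1(\xi)\chi_1(y)$.

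The moments $\mu_0=\int w\,dy$ and $\mu_1=\int y_1w\,dy$ satisfy
\[
(G\p_\xi+H\p_\eta)\p_\eta\mu_0=0,\qquad(G\p_\xi+H\p_\eta)\p_\eta\mu_1=(2E^1\p_\eta+Q^1)\mu_0 .
\]
The operator $G\p_\xi+H\p_\eta$ is symmetric hyperbolic. By uniqueness,
\[
\mu_0=\varphi(\xi),\qquad\mu_1=\eta\,\varphi_1(\xi).
\]
For large $t$, \eqref{parab} and the Cauchy--Schwarz inequality now give
\[
t\lesssim\|\mu_1(t)\|_{L^2_x}\lesssim t\,\|w(t)\|_{L^2(\{|\xi|\le R\})}.
\]
Assertion (ii) follows from Poincar\'e's inequality for $\dot u=Mw$.

We record one more consequence. Regard $\hat w(t,\cdot,\zeta)$ as a function of $\zeta$ with values in $L^2_x(\{|\xi|\le R\})$. It has exponential type $O(t^{1/2})$ by \eqref{parab}, and its $\zeta_1$-derivative at $0$ is $-i\mu_1$. By Bernstein's inequality, its norm is $\gtrsim t^{1/2}$ at some real $\zeta_0$. Convolve $\dot u$ in $y$ with a real $C_c^\infty$ function of unit $L^2$ norm whose Fourier transform is concentrated near $\pm\zeta_0$. By Young's inequality, the resulting solution has data of size $O(1)$ in $H^{N+1}\times H^N$, uniformly in $t$. Its energy norm at time $t$ is $\gtrsim t^{1/2}$.

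\subsection{Conclusion of the Proof}

Suppose that the wave were globally stable. Apply \eqref{stab} to $\ep$ times the data of $\dot u$, divide by $\ep$, and let $\ep\to0$ with $t$ fixed. By the local theory, $\p\dot u$ would be bounded in every Sobolev space, and its $L^2$ norm over $\{|\xi|\le R\}$ would tend to zero. This contradicts (i) or (ii).

It remains to prove the last assertion. Let $N$ and $\ep$ be given. In both cases, we have found a time $T$ and a solution of $\mathcal L\dot u=0$ whose data lie in $C_c^\infty$, have norm at most $1$ in $H^{N+1}\times H^N$, and lead to $\|\p\dot u(T)\|_{H^m}\ge2\ep^{-2}$. Multiply these data by $\ep\ell^{-1/2}$, where $\ell$ is a large integer. The corresponding nonlinear solution exists on $[0,T]$ and satisfies $\|\p u(T)\|_{H^m}\ge\ep^{-1}\ell^{-1/2}$. By Lemma \ref{speed}, it has $\ell$ translates in $y$ with disjoint supports on $[0,T]$. Their sum is a solution with the required properties. This proves Theorem \ref{thm2}.

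\begin{rem}\label{blow}
The failure of \eqref{T} can cause blowup for arbitrarily small data with fixed support. Consider the system
\[
\Box v^1=0,\qquad\Box v^2+\mm^{\alpha\beta}\p_\alpha v^2\p_\beta v^2=v^1_x\,v^2_{y_1}-v^1_{y_1}v^2_x ,
\]
and a nonconstant wave $(f(\xi),0)$. By Nirenberg's transformation, $(f,\log(1\pm\ep V))$ is a solution whenever $\Box V=\frac12f'V_{y_1}$. The moments $\mu_l=\int y_1^lV\,dy$ satisfy
\[
\p_\xi\p_\eta\mu_l=l(l-1)\mu_{l-2}-\tfrac l2f'\mu_{l-1}.
\]
Choose data supported in $r\le R$ so that $\mu_0$ is a function of $\xi$ equal to $1$ on $\operatorname{supp}f'$. For $|\xi|\le R$, $\eta\ge R$, and $l\ge1$, induction shows that $\mu_l$ is a polynomial in $\eta$ with leading term $(f(-R)-f(\xi))^l\eta^l/(2^ll!)$. Taking $l=3$ and using \eqref{parab}, we get $\|V(t)\|_{L^\infty}\gtrsim t^{1/2}$ for large $t$. Hence, for every small $\ep$, one of the two solutions blows up by time $O(\ep^{-2})$.
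\end{rem}

\end{document}
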